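\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^{n-1}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Com}{\mathcal{C}}
\newcommand{\Sl}{\mathcal{S}}
\newcommand{\Hd}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\snail}{\textnormal{\texttt{snail}}}
\newcommand{\size}{\textnormal{\texttt{size}}}
\newcommand{\fl}{\textnormal{\texttt{flat}}}
\newcommand{\exs}{\textnormal{\texttt{exs}}}
\newcommand{\mint}{\mathop{\int\hskip -1.05em -\,\!\!\!}\nolimits}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title[Nonlocal one-phase free boundaries]{Regularity of nonlocal one-phase free boundaries\\ of order close to two}
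\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R35, 35R11, 49N60}
\keywords{Bernoulli problem, fractional Laplacian, singular set, improvement of flatness}

\begin{document}

\begin{abstract}
We study minimizers of
$$
w\mapsto \frac{1-s}{2}\iint \kappa\Big(\frac{x-y}{|x-y|}\Big)\frac{|w(x)-w(y)|^2}{|x-y|^{n+2s}}\dd x\dd y+|\{w>0\}|\,,
$$
where $\kappa$ is even, measurable, and lies between two positive constants. If $s$ is close to $1$, their free boundaries are $C^{1,\alpha}$-regular for $n\le4$. In higher dimensions they have locally finite area, and a singular set of dimension at most $n-5+o(1)$ as $s\to1$.
\end{abstract}

\maketitle

\section{Introduction}

The one-phase Bernoulli problem consists in minimizing
\begin{equation}\label{local}
w\mapsto\int_\Omega|Dw|^2\dd x+|\{w>0\}\cap\Omega|
\end{equation}
among nonnegative functions with given boundary values. By the work of Alt and Caffarelli \cite{AC} and Weiss \cite{W}, the free boundary $\partial\{u>0\}$ of a minimizer is smooth outside a set of dimension at most $n-n_*$. Here $n_*$ is the first dimension in which a singular minimizing cone exists. The theorems of Caffarelli, Jerison and Kenig \cite{CJK}, Jerison and Savin \cite{JS}, and De Silva and Jerison \cite{DJ} give
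$$
5\le n_*\le 7\,.
$$
The nonlocal counterpart of \eqref{local}, also known as the thin one-phase problem, is
\begin{equation}\label{model}
w\mapsto\frac{1-s}{2}\iint_{\R^{2n}\setminus(\Omega^c)^2}\frac{|w(x)-w(y)|^2}{|x-y|^{n+2s}}\dd x\dd y+|\{w>0\}\cap\Omega|\,,\qquad 0<s<1\,.
\end{equation}
It was introduced by Caffarelli, Roquejoffre and Sire \cite{CRS}. Flat free boundaries are regular, by De Silva and Roquejoffre \cite{DR} for $s=1/2$ and by De Silva, Savin and Sire \cite{DSS} for all $s$. Singularities are excluded in the plane, and have codimension at least three in general. This is due to De Silva and Savin \cite{DSa} for $s=1/2$, and to Engelstein, Kauranen, Prats, Sakellaris and Sire \cite{EKPSS} for all $s$. In higher dimensions, Fern\'andez-Real and Ros-Oton \cite{FR} ruled out axially symmetric stable cones for $n\le5$. Without symmetry assumptions, the question of whether singularities occur in $\R^3$ or $\R^4$ has, to our knowledge, not been answered for any value of $s$. We answer it for $s$ close to $1$.

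\begin{theorem}\label{t1}
There is an absolute constant $s_*<1$ such that, if $s_*\le s<1$ and $2\le n<n_*$, then the free boundary of every minimizer of \eqref{model} is a $C^{1,1/2}$-hypersurface in $\Omega$. This applies in particular to $n=3$ and $n=4$.
\end{theorem}

There is a corresponding Bernstein type theorem, in which neither homogeneity nor a growth condition is assumed.

\begin{theorem}\label{t2}
Let $s$ and $n$ be as in Theorem \ref{t1}. Every minimizer of \eqref{model} in $\R^n$ with nonempty free boundary has the form $(\xi\cdot(x-x_0))_+^s$. In particular, there are no singular minimizing cones.
\end{theorem}

We use neither the extension problem nor a monotonicity formula for \eqref{model}, and so we can treat anisotropic kernels as well. For these much less is known. Ros-Oton and Weidner proved optimal regularity and nondegeneracy of minimizers \cite{RW1}. Under some regularity of the kernel on the sphere, they also showed that flat free boundaries are $C^{1,\alpha}$, that regular points are dense, and that all points are regular in the plane \cite{RW2}. We are not aware of any earlier estimate of codimension greater than one for the singular set in this setting, or of any area bound for the free boundary. Theorems \ref{t3}--\ref{t5} below provide both for $s$ close to $1$, with kernels that are only measurable on the sphere.

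The guiding idea comes from the work of De Filippis and Mingione on mixed local and nonlocal functionals \cite{DM}. They obtain all the decay from the regularity theory of the \emph{local} problem. The nonlocal interactions are carried through the iteration inside a single excess, the sum of a local oscillation and of a Campanato type tail called \texttt{snail}. We apply this scheme to free boundaries. The oscillation is replaced by the flatness of $u^{1/s}$, and the \texttt{snail} measures the distance of $u$ from a half-space solution outside the ball.

In \cite{DM} the nonlocal term is small because it has lower order. Our functional has no local term and is scale invariant, so smallness has to come from the factor $1-s$. The difficulty is that the passage to the limit $s\to1$ is singular at the free boundary. Solutions behave there like $d^s$, where $d$ is the distance from the free boundary, and $d^s/d$ is unbounded for every $s<1$. Lemma \ref{barrier} shows that the operator nevertheless acts on perturbed half-space solutions as a second order operator does, \emph{uniformly in $d$}. The linearized problem is then a local Neumann problem.

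Some further debts should be recorded. Caffarelli and Valdinoci \cite{CV} transferred the regularity theory of minimal surfaces to nonlocal minimal surfaces of order close to the classical one, and Theorem \ref{t1} is the analogue of their result; see also \cite{CS2} for equations. The viscosity approach to improvement of flatness is due to De Silva \cite{DS}, and a version with tails, for fixed $s$, is in \cite{RW2}. Tails go back to \cite{DKP}, and the name \texttt{snail} to \cite{BL}. Unlike \cite{DS,RW2}, we need no partial Harnack inequality at the free boundary. We use instead the half-relaxed limits of Barles and Perthame \cite{BP} and the mean value inequality.

\subsection{Assumptions and results}

Throughout the paper $n\ge2$, $3/4\le s<1$, and
\begin{equation}\label{assK}
K(h)=(1-s)\frac{\kappa(h/|h|)}{|h|^{n+2s}}\,,\qquad \kappa(\theta)=\kappa(-\theta)\,,\qquad \Lambda^{-1}\le\kappa\le\Lambda\,,
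\end{equation}
where $\kappa$ is measurable on $\Sn$. We set
$$
Lv(x):={\rm p.v.}\!\int (v(x)-v(y))K(x-y)\dd y\,,\qquad
\E(v,\varphi):=\frac12\iint(v(x)-v(y))(\varphi(x)-\varphi(y))K(x-y)\dd x\dd y\,.
$$
Let $\Omega\subset\R^n$ be open, and let $u\colon\R^n\to[0,\infty)$ satisfy $u\in H^s_{\rm loc}(\Omega)$ and $\int u\,(1+|x|)^{-n-2s}\dd x<\infty$. We call $u$ a \emph{minimizer in $\Omega$} if
\begin{equation}\label{min}
2\E(u,\varphi)+\E(\varphi,\varphi)+|\{u+\varphi>0\}\cap D|-|\{u>0\}\cap D|\ge0
\end{equation}
whenever $D\Subset\Omega$ is open and $\varphi\in H^s(\R^n)$ is supported in $D$. For $\kappa\equiv1$ this includes the minimizers of \eqref{model}. Other positive constants in front of the two terms of the functional are absorbed by multiplying $u$ by a constant. The notion is invariant under $u\mapsto r^{-s}u(x_0+r\,\cdot)$. Minimizers are continuous in $\Omega$ (Lemma \ref{growth}), and their free boundary is $F(u):=\Omega\cap\partial\{u>0\}$.

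Let $m(\xi):=\int(1-\cos(\xi\cdot h))K(h)\dd h$ be the symbol of $L$, and define
$$
N(\xi):=\big(\Gamma(1+s)^2m(\xi)\big)^{1/(2s)}\,,\qquad \Sl:=\{\xi\in\R^n: N(\xi)=1\}\,,\qquad H_\xi(x):=(\xi\cdot x)_+^s\,.
$$
The functions $H_\xi$ with $\xi\in\Sl$ are the half-space solutions. For a function $v$ we put
\begin{equation}\label{snail}
\snail(v;B_r(x_0)):=(1-s)r^{2s}\int_{\R^n\setminus B_r(x_0)}\frac{|v(y)|}{|y-x_0|^{n+2s}}\dd y\,.
\end{equation}
Given $u$ and $\xi\in\Sl$, we denote by $\fl(x_0,r,\xi)$ the least $\eps\ge0$ such that
$$
(\xi\cdot(x-x_0)-\eps r)_+^s\le u(x)\le(\xi\cdot(x-x_0)+\eps r)_+^s\qquad\text{in }B_r(x_0)\,.
$$
Our excess is the scale invariant quantity
\begin{equation}\label{exs}
\exs(x_0,r,\xi):=\fl(x_0,r,\xi)+r^{-s}\,\snail\big(u-H_\xi(\cdot-x_0);B_r(x_0)\big)\,.
\end{equation}

\begin{theorem}[Uniform $\eps$-regularity]\label{t3}
For every $\alpha\in(0,1)$ there exist $s_0<1$, $\eps_0>0$ and $c\ge1$, depending only on $n,\Lambda,\alpha$, with the following property. Assume \eqref{assK} with $s\ge s_0$. Let $u$ be a minimizer in $B_1$ such that $\eps:=\exs(0,1,\xi)\le\eps_0$ for some $\xi\in\Sl$. Then, in $B_{1/4}$, the set $\{u>0\}$ is the region above the graph, in the direction $\xi$, of a function with $C^{1,\alpha}$-norm at most $c\eps$. Moreover, for every $y\in F(u)\cap B_{1/2}$ there is $\xi(y)\in\Sl$ with $|\xi(y)-\xi|\le c\eps$ and
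\begin{equation}\label{camp}
\exs(y,r,\xi(y))\le c\,\eps\,r^\alpha\qquad\text{for all }r\le1/2\,.
\end{equation}
\end{theorem}

\begin{theorem}[Full regularity below the critical dimension]\label{t4}
Let $n<n_*$ and $\alpha\in(0,1)$. There exist $s_1<1$ and $c\ge1$, depending only on $n,\Lambda,\alpha$, with the following property. Assume \eqref{assK} with $s\ge s_1$, and let $u$ be a minimizer in $B_1$ with $0\in F(u)$. Then $F(u)\cap B_{1/c}$ is a graph with $C^{1,\alpha}$-norm at most $c$, and there is $\xi\in\Sl$ such that
\begin{equation}\label{camp2}
\exs(0,r,\xi)\le c\,r^\alpha\qquad\text{for all }r\le1/c\,.
\end{equation}
Every minimizer in $\R^n$ with nonempty free boundary is a translate of some $H_\xi$, $\xi\in\Sl$.
\end{theorem}

For fixed $\alpha$, let $\Sigma(u)$ be the set of points of $F(u)$ near which $F(u)$ is not a $C^{1,\alpha}$-hypersurface. It is relatively closed in $\Omega$.

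\begin{theorem}[Singular set and area bound]\label{t5}
Let $\alpha\in(0,1)$ and $\max\{0,n-n_*\}<d\le n-1$. There exist $s_2<1$ and $c\ge1$, depending only on $n,\Lambda,\alpha,d$, with the following property. Assume \eqref{assK} with $s\ge s_2$, and let $u$ be a minimizer in $\Omega$. Then
$$
\Hd^d(\Sigma(u))=0\,,\qquad\text{and}\qquad \Hd^{n-1}(F(u)\cap B_r(x_0))\le c\,r^{n-1}\quad\text{whenever }B_{2r}(x_0)\subset\Omega\,.
$$
\end{theorem}

Theorems \ref{t1} and \ref{t2} are the case $\kappa\equiv1$, $\alpha=1/2$ of Theorem \ref{t4}. The constants in Theorems \ref{t4} and \ref{t5} depend neither on the size of $u$ nor on its exterior values, and they do not degenerate as $s\to1$.

\begin{remark}
For the functional \eqref{model}, the dimension reduction in \cite{EKPSS} bounds the singular set in terms of the first dimension with a singular minimizing cone. Together with Theorem \ref{t2}, it shows that the singular set has dimension at most $n-n_*\le n-5$, in every dimension $n\ge n_*$ and for every $s\ge s_*$.
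\end{remark}

\subsection{Scope of the results}

The thresholds on $s$ are found by compactness and are not explicit. Nothing is claimed for the other values of $s$; in particular, we do not decide the three-dimensional problem for $s=1/2$. We also do not construct singular minimizers. On the other hand, the local problem enters only through the number $n_*$, so any improvement of the bound $n_*\ge5$ carries over at once.

\section{Preliminaries}

\subsection{Notation}

We denote by $c\ge1$ a constant that may change from line to line and that depends only on $n$ and $\Lambda$, unless further dependences are indicated. It never depends on $s$. Such constants are called universal. Equations and inequalities involving $L$ are understood in the weak sense, through $\E$. For a minimizer $u$ we write
$$
\size(x,r):=\sup_{B_r(x)}u+\snail(u;B_r(x))\,.
$$

\subsection{The operator}

In polar coordinates,
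$$
m(\xi)=c_s\int_{\Sn}\kappa(\theta)|\theta\cdot\xi|^{2s}\dd\theta\,,\qquad c_s:=(1-s)\int_0^\infty\frac{1-\cos r}{r^{1+2s}}\dd r\,,\qquad \lim_{s\to1}c_s=\frac14\,.
$$
Hence $c^{-1}|\xi|^{2s}\le m(\xi)\le c|\xi|^{2s}$, and $c^{-1}\le|\xi|\le c$ on $\Sl$. We have $\E(\varphi,\varphi)=\int m|\hat\varphi|^2$ and $|L\psi|\le c\|\psi\|_{C^2}$. If $\varphi$ vanishes outside a ball of radius $r$, then $\|\varphi\|_{L^2}^2\le cr^{2s}\E(\varphi,\varphi)$. We associate with $\kappa$ the uniformly positive definite matrix
$$
M(\kappa):=\frac14\int_{\Sn}\kappa(\theta)\,\theta\otimes\theta\dd\theta\,.
$$
If $s_k\to1$ and $M(\kappa_k)\to M$, the formula for $m$ gives, for the corresponding $m_k$ and $N_k$,
\begin{equation}\label{symb}
m_k(\xi)\to M\xi\cdot\xi\quad\text{pointwise}\,,\qquad N_k(\xi)\to(M\xi\cdot\xi)^{1/2}\quad\text{in }C^1_{\rm loc}(\R^n\setminus\{0\})\,.
\end{equation}
For $\psi\in C_c^\infty(\R^n)$, expanding the squares gives
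\begin{equation}\label{prod}
\E(\psi v,\psi v)=\E(v,\psi^2v)+\Com_\psi(v)\,,\qquad \Com_\psi(v):=\frac12\iint v(x)v(y)(\psi(x)-\psi(y))^2K(x-y)\dd x\dd y\,.
\end{equation}
If $\supp\psi\subset B_r$, splitting the integral according to whether both points lie in $B_r$ gives
\begin{equation}\label{comm}
|\Com_\psi(v)|\le c(\psi,r)\sup_{B_r}|v|\,\Big(\sup_{B_r}|v|+\snail(v;B_r)\Big)\,.
\end{equation}
On functions of $\xi\cdot x$, the operator $L$ acts as $m(\xi)$ times the one-dimensional fractional Laplacian. The classical formula for $(-\partial_t^2)^st_+^s$ therefore yields, for $\xi\ne0$ and in the sense of distributions,
\begin{equation}\label{LH}
LH_\xi=-m(\xi)\frac{\Gamma(1+s)}{\Gamma(1-s)}\,|\xi\cdot x|^{-s}\,\mathbf{1}_{\{\xi\cdot x<0\}}\,.
\end{equation}

\subsection{Known results and two inequalities}

The next estimates hold with constants that are stable as $s\to1$; see \cite[Section 6]{Co}, and also \cite{CS,DKP}.

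\begin{lemma}\label{known}
There are universal $c\ge1$ and $\beta\in(0,1)$ such that the following hold.
\begin{itemize}
\item[(i)] If $Lv=0$ in $B_{2r}$ and $v\ge0$ in $\R^n$, then $\sup_{B_r}v\le c\inf_{B_r}v$.
\item[(ii)] If $Lv=0$ in $B_r$, then $r^\beta[v]_{C^{0,\beta}(B_{r/2})}\le c\sup_{B_r}|v|+c\,\snail(v;B_r)$.
\item[(iii)] If $Lv\le0$ in $B_{2r}$ and $v\ge0$ in $\R^n$, then $\sup_{B_r}v\le c\big(\mint_{B_{2r}}v^2\dd x\big)^{1/2}+c\,\snail(v;B_r)$.
\end{itemize}
\end{lemma}

From the local theory we need the following statement, see \cite{AC,W} and \cite[Theorem 1.4]{V}. A linear change of variables reduces it to the case of the identity matrix.

\begin{lemma}\label{ACW}
Let $M$ be symmetric and positive definite, and let $u\ge0$ be a local minimizer of $\int MDw\cdot Dw\dd x+|\{w>0\}|$ in $\R^n$. There is a closed set ${\rm Sing}(u)\subset F(u)$, empty if $n<n_*$ and of Hausdorff dimension at most $n-n_*$ otherwise, with this property. For every $y\in F(u)\setminus{\rm Sing}(u)$ there is $\xi$ with $M\xi\cdot\xi=1$ such that, for every $\eta>0$ and all small $r$,
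\begin{equation}\label{locflat}
(\xi\cdot(x-y)-\eta r)_+\le u(x)\le(\xi\cdot(x-y)+\eta r)_+\qquad\text{in }B_{2r}(y)\,.
\end{equation}
\end{lemma}

Finally, for $A\neq0$ and $B\in\R$, and with the convention $A_+^{s-1}=0$ for $A<0$, we have
\begin{align}
|(A+B)_+^s-A_+^s|&\le|B||A|^{s-1}\,,\label{el1}\\
|(A+B)_+^s-A_+^s-sA_+^{s-1}B|&\le c|B|^{3/2}|A|^{s-3/2}\,.\label{el2}
\end{align}
Inequality \eqref{el1} follows from the concavity of $t^s$ if $A>0$, and from Young's inequality if $A<0$. Inequality \eqref{el2} follows from Taylor's formula if $|B|\le|A|/2$, and from \eqref{el1} otherwise.

\subsection{Growth and nondegeneracy}

For fixed $s$, results like the next two are in \cite{CRS,RW1}. We give proofs, because uniformity in $s$ is essential here.

\begin{lemma}\label{growth}
Let $u$ be a minimizer in $\Omega$. Then $u$ is continuous in $\Omega$, $Lu\le0$ in $\Omega$, and $Lu=0$ in $\Omega\cap\{u>0\}$. Moreover, $\E(u,\psi u)=0$ for every $\psi\in C^\infty_c(\Omega)$. If $B_{2r}(x)\Subset\Omega$, then
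\begin{align}
\size(x,r)&\le c\,(u(x)+r^s)\,,\label{gr}\\
|\E(u,\varphi)|&\le c\,r^{n-s}\|\varphi\|_{L^\infty}\qquad\text{for $\varphi\in H^s(\R^n)$ supported in $B_{r/4}(x)$}\,.\label{mass}
\end{align}
If $B_{8t}(x)\subset\Omega$, $t\le1/8$ and $|x-y|\le t^2$, then
\begin{equation}\label{mod}
|u(x)-u(y)|\le c\,(t^s+t^\beta u(x))\,.
\end{equation}
\end{lemma}

\begin{proof}
The perturbations $-t\varphi$, with $\varphi\ge0$ and $t>0$, and $t\psi u$, with $|t|$ small, do not enlarge the positivity set. Letting $t\to0$ in \eqref{min} gives $Lu\le0$ and $\E(u,\psi u)=0$.

Let $x$ be a Lebesgue point of $u$, and center all balls at $x$. For $t\le2r$, let $h_t$ solve $Lh_t=0$ in $B_t$ with $h_t=u$ outside $B_t$. Taking $\varphi=h_t-u$ in \eqref{min} gives $\E(\varphi,\varphi)\le|B_t|$, so that
$$
\mint_{B_t}|h_t-u|\dd y\le ct^s\,.
$$
By the maximum principle, $h_t\ge h_{t/2}\ge u$ in $\R^n$. Lemma \ref{known}(i), applied to $h_t-h_{t/2}$ and to $h_t$, gives
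$$
h_t(x)-h_{t/2}(x)\le c\mint_{B_{t/4}}(h_t-u)\dd y\le ct^s\,,\qquad h_t(x)\le c\mint_{B_{t/2}}u\dd y+ct^s\,.
$$
We sum the first inequality over $t=2^{1-j}r$, $j\ge0$, and let $t\to0$ in the second. This gives $h_{2r}(x)\le c(u(x)+r^s)$. Using Lemma \ref{known}(i) once more,
\begin{equation}\label{gr0}
\sup_{B_r}u\le\sup_{B_r}h_{2r}\le c\,(u(x)+r^s)\,.
\end{equation}

Next, let $\psi$ be a standard cut-off function supported in $B_{r/2}$, with $\psi=1$ on $B_{r/4}$. Taking $\varphi=r^s\psi$ in \eqref{min} gives $-\E(u,\psi)\le cr^{n-s}$. Then \eqref{mass} follows, because $\|\varphi\|_{L^\infty}\psi\pm\varphi\ge0$ and $Lu\le0$. We have $|L\psi|\le cr^{-2s}$, while $-L\psi(y)\ge c^{-1}(1-s)r^n|y-x|^{-n-2s}$ outside $B_r$. Therefore
$$
cr^{n-s}\ge-\int uL\psi\dd y\ge r^{n-2s}\Big(c^{-1}\snail(u;B_r)-c\sup_{B_r}u\Big)\,.
$$
Together with \eqref{gr0}, this proves \eqref{gr} at Lebesgue points.

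Let $Z$ be the closure in $\Omega$ of the set of Lebesgue points at which $u=0$. In $\Omega\setminus Z$ we have $u>0$ almost everywhere, so \eqref{min} gives $Lu=0$ there, and $u$ is continuous there. By \eqref{gr0}, $\sup_{B_r(z)}u\le cr^s$ for $z\in Z$ and small $r$. Hence $u$ is continuous in $\Omega$, $Z=\Omega\cap\{u=0\}$, and \eqref{gr} holds at every point. Finally, if $B_t(x)$ meets $Z$, then \eqref{mod} follows from \eqref{gr} at a point of $Z\cap B_t(x)$. Otherwise it follows from Lemma \ref{known}(ii) on $B_t(x)$ and \eqref{gr}.
\end{proof}

\begin{lemma}\label{nondeg}
There is a universal $\delta_0>0$ such that, if $u$ is a minimizer in $B_r(x)$ and $\size(x,r)\le\delta_0r^s$, then $u=0$ in $B_{r/2}(x)$.
\end{lemma}

\begin{proof}
We may take $x=0$, $r=1$. Let $\sigma:=\size(0,1)\le1$, and let $\psi\in C^\infty_c(B_{3/4})$ be a cut-off function equal to $1$ on $B_{1/2}$. We take $\varphi=-\psi u$ in \eqref{min}. Since $\E(u,\psi u)=\E(u,\psi^2u)=0$, \eqref{prod} and \eqref{comm} give
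$$
|\{u>0\}\cap B_{1/2}|\le\Com_\psi(u)\le c\sigma^2\,.
$$
Thus $\int_{B_{1/2}}u\le c\sigma^3$ and $\int_{B_{1/2}}u^2\le c\sigma^4$. For $\tau\le1/4$ we have $\snail(u;B_\tau)\le\tau^{-n}\int_{B_{1/2}}u+c\tau^{2s}\sigma$, and Lemma \ref{known}(iii) yields
$$
\size(0,\tau)\le c\,(\tau^{-n}\sigma+\tau^{2s})\,\sigma\,.
$$
We fix $\tau$ with $c\tau^{3/4}\le1/2$, and then $\delta_1\le1$ with $c\tau^{-n}\delta_1\le\tau/2$. If $\sigma\le\delta_1$, then $\size(0,\tau)\le\delta_1\tau^s$. Iterating, we find $u(0)=0$. Since $\size(y,1/2)\le c\,\size(0,1)$ for $y\in B_{1/2}$, the same argument applies at every such $y$, provided $\delta_0$ is small enough.
\end{proof}

\subsection{Compactness}

We consider sequences of kernels $K_k$ satisfying \eqref{assK} with the same $\Lambda$, of one of two types:
\begin{itemize}
\item[(A)] $K_k=K$ does not depend on $k$; we set $\E_\infty:=\E$, $m_\infty:=m$ and $s_\infty:=s$.
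\item[(B)] $s_k\to1$ and $M(\kappa_k)\to M$; we set $\E_\infty(v,\varphi):=\int MDv\cdot D\varphi\dd x$, $m_\infty(\xi):=M\xi\cdot\xi$ and $s_\infty:=1$.
\end{itemize}
Objects associated with $K_k$ carry the index $k$.

\begin{lemma}\label{compact}
Let $u_k$ be a minimizer for $K_k$ in $B_{R_k}$, with $R_k\to\infty$ and $\sup_ku_k(0)<\infty$. Then a subsequence converges locally uniformly to a function $u\in H^{s_\infty}_{\rm loc}(\R^n)$ that is a minimizer for $\E_\infty$ in $\R^n$.
\begin{itemize}
\item In case {\rm(A)}, if $0\in F(u_k)$ for all $k$, then $u\not\equiv0$.
\item In case {\rm(B)}, $\snail_k(u_k;B)\to0$ for every ball $B$. If $u=0$ in an open set, then $u_k=0$ on any given compact subset of it for large $k$.
\end{itemize}
\end{lemma}

\begin{proof}
In this proof constants also depend on $\sup_k u_k(0)$. By \eqref{gr}, for $1\le T<R_k/2$,
\begin{equation}\label{tight}
\sup_{B_T}u_k\le cT^{s_k}\,,\qquad(1-s_k)\int_{\R^n\setminus B_T}\frac{u_k(y)}{|y|^{n+2s_k}}\dd y\le cT^{-3/4}\,.
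\end{equation}
By \eqref{mod}, a subsequence converges locally uniformly to some $u$ with $0\le u\le c(1+|x|)^{s_\infty}$. Splitting the integral in \eqref{snail} at a large radius $T$, we see from \eqref{tight} that $\snail_k(u_k;B)\to0$ in case (B). The same holds in case (A) if $u\equiv0$. The two itemized assertions now follow from Lemma \ref{nondeg}.

Let $\psi\in C^\infty_c(\R^n)$. By \eqref{prod}, \eqref{comm} and Lemma \ref{growth}, $\E_k(\psi u_k,\psi u_k)=\Com_{k,\psi}(u_k)$ is bounded. So the functions $m_k^{1/2}\widehat{\psi u_k}$ are bounded in $L^2$ and converge pointwise. It follows that $\psi u\in H^{s_\infty}$ and
\begin{equation}\label{weak}
m_k^{1/2}\widehat{\psi u_k}\rightharpoonup m_\infty^{1/2}\widehat{\psi u}\quad\text{in }L^2\,,\qquad m_k^{1/2}\hat\varphi\to m_\infty^{1/2}\hat\varphi\quad\text{in $L^2$, for every }\varphi\in H^{s_\infty}\,.
\end{equation}
The second statement follows by dominated convergence. Fix $\varphi\in H^{s_\infty}$ supported in $B_\varrho$, and a cut-off function $\chi$ equal to $1$ on $B_T$, with $T\ge2\varrho+1$. Replacing $u_k$ by $\chi u_k$ changes $\E_k(u_k,\varphi)$ by at most $cT^{-3/4}\|\varphi\|_{L^1}$, and the same is true for $\E_\infty(u,\varphi)$. Hence
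$$
\E_k(u_k,\varphi)\to\E_\infty(u,\varphi)\,,\qquad\E_k(\varphi,\varphi)\to\E_\infty(\varphi,\varphi)\,.
$$

Now let $\varrho'>\varrho$, let $\psi\in C_c^\infty(B_{\varrho'})$ equal $1$ on $B_\varrho$, and put $z_k:=\psi(u_k-u)$. Since $z_k\to0$ uniformly, \eqref{mass} gives $\E_k(u_k,z_k)\to0$ and $\E_k(u_k,\psi z_k)\to0$. By \eqref{weak}, $\E_k(\chi u,\psi z_k)\to0$ for a cut-off function $\chi$ equal to $1$ on $B_{2\varrho'}$. Also $|\E_k((1-\chi)u,\psi z_k)|\le c(\varrho')\|\psi z_k\|_{L^1}\to0$. Therefore \eqref{prod} and \eqref{comm} give
$$
\E_k(z_k,z_k)=\E_k(u_k-u,\psi z_k)+\Com_{k,\psi}(u_k-u)\to0\,.
$$
We test the minimality of $u_k$ with $\varphi-z_k$. As $u_k+\varphi-z_k=u+\varphi$ in $B_\varrho$, we obtain
$$
2\E_\infty(u,\varphi)+\E_\infty(\varphi,\varphi)+|\{u+\varphi>0\}\cap B_\varrho|+|B_{\varrho'}\setminus B_\varrho|\ge\liminf_k|\{u_k>0\}\cap B_\varrho|\ge|\{u>0\}\cap B_\varrho|\,.
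$$
Letting $\varrho'\downarrow\varrho$ completes the proof.
\end{proof}

\subsection{The free boundary condition}

The following viscosity form of the free boundary condition is known for the kernels of \cite{RW2}. The proof below requires no regularity of $\kappa$.

\begin{lemma}\label{visc}
Let $u$ be a minimizer and $x_0\in F(u)$. Let $\rho$ be of class $C^1$, with $\rho(x_0)=0$ and $\xi:=D\rho(x_0)\ne0$. If $u\le\rho_+^s$ near $x_0$, then $N(\xi)\ge1$. If $u\ge\rho_+^s$ near $x_0$, then $N(\xi)\le1$.
\end{lemma}

\begin{proof}
We first show that if $H:=H_\xi$ is a minimizer in $\R^n$, then $N(\xi)=1$. For $t=\pm1$ put $H^t:=(\xi\cdot x+t)_+^s$ and $g:=H^t-H$. Let $\zeta(x):=\zeta_0(x/R)$, where $\zeta_0\in C_c^\infty(\R^n)$ and $0\le\zeta_0\le1$. For $\varphi:=\zeta g$, identity \eqref{prod} gives
\begin{equation}\label{shift}
2\E(H,\varphi)+\E(\varphi,\varphi)=\int(2\zeta-\zeta^2)g\,LH\dd x+\int\zeta^2g\,LH^t\dd x+\Com_\zeta(g)\,.
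\end{equation}
By \eqref{el1}, $|g|\le|\xi\cdot x|^{s-1}$. Using $2|g(x)g(y)|\le g(x)^2+g(y)^2$ and scaling, we get $\Com_\zeta(g)=O(R^{n-2})$ as $R\to\infty$.

By \eqref{LH}, only the first integral in \eqref{shift} is nonzero for $t=1$, and only the second for $t=-1$. In each case the integrand is supported in the slab between $\{\xi\cdot x=0\}$ and $\{\xi\cdot x=-t\}$. For $t=1$, the positivity set of $H+\varphi$ gains at most the part of the slab inside $\supp\zeta$. For $t=-1$, it gains nothing and loses the part of the slab where $\zeta=1$. We insert $\varphi$ in \eqref{min}, multiply by $|\xi|R^{1-n}$ and let $R\to\infty$. Since $\int_0^1r^{-s}(1-r)^s\dd r=\Gamma(1-s)\Gamma(1+s)$, the two choices of $t$ give
$$
N(\xi)^{2s}\int_{\xi^\perp}(2\zeta_0-\zeta_0^2)\le\Hd^{n-1}(\xi^\perp\cap\supp\zeta_0)\,,\qquad
N(\xi)^{2s}\int_{\xi^\perp}\zeta_0^2\ge\Hd^{n-1}(\xi^\perp\cap\{\zeta_0=1\})\,.
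$$
Letting $\zeta_0$ approach the characteristic function of $B_1$, we conclude that $N(\xi)=1$.

Now assume that $u\le\rho_+^s$ near $x_0$. By Lemma \ref{compact}, along a sequence $r\to0$ the functions $r^{-s}u(x_0+r\,\cdot)$ converge to a minimizer $v\not\equiv0$ in $\R^n$, and $v\le H_\xi$. Set
$$
\lambda:=\sup_{\{\xi\cdot x>0\}}v/H_\xi\in(0,1]\,.
$$
Take a maximizing sequence $y_j$, and let $t_j:=\xi\cdot y_j$. Again by Lemma \ref{compact}, a subsequence of $t_j^{-s}v(y_j+t_j\,\cdot)$ converges to a minimizer $w$ in $\R^n$. It satisfies $w\le\lambda(1+\xi\cdot x)_+^s$ in $\R^n$ and $w(0)=\lambda$. The difference $z$ of the two sides is nonnegative, satisfies $Lz=0$ near $0$, and vanishes at $0$. By Lemma \ref{known}(i), $z=0$ in a ball. As $K>0$, the equation in that ball forces $z\equiv0$. Thus a translate of $H_{\lambda^{1/s}\xi}$ is a minimizer, and the first part gives $N(\xi)=\lambda^{-1/s}\ge1$.

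If $u\ge\rho_+^s$ near $x_0$, the same argument applies with $\lambda:=\inf_{\{\xi\cdot x>0\}}v/H_\xi\ge1$.
\end{proof}

\section{Quantities measuring flatness}

We now describe how the excess \eqref{exs} changes with the ball and with the slope. The important point is \eqref{snaildecay}, which plays the role of \cite[Lemma 3.1]{DM}. The old \texttt{snail} is damped by $\tau^s$, and everything else that enters the new \texttt{snail} carries a factor $1-s$.

\begin{lemma}\label{quant}
Let $u$ be a minimizer in $B_1$, let $\xi,\xi'\in\Sl$ and $0<\tau\le1/2$. Below, $c_\tau$ depends only on $n,\Lambda,\tau$. We have
\begin{equation}\label{pointw}
|u-H_\xi|\le\fl(0,1,\xi)\,|\xi\cdot x|^{s-1}\qquad\text{a.e. in }B_1\,,
\end{equation}
\begin{equation}\label{snaildecay}
\tau^{-s}\snail(u-H_{\xi'};B_\tau)\le\tau^s\snail(u-H_\xi;B_1)+(1-s)c_\tau\big[\fl(0,1,\xi)+|\xi-\xi'|\big]\,.
\end{equation}
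If $B_r(y)\subset B_1$ and $r\ge\tau$, then
\begin{equation}\label{change}
\exs(y,r,\xi')\le c_\tau\big[\exs(0,1,\xi)+|\xi-\xi'|+|\xi\cdot y|\big]\,.
\end{equation}
If $x\in B_{1/2}$ and $\ell$ is an affine function with $|\ell(y)-\xi\cdot y|\le\eta(1+|y|)$ on $\R^n$, then
\begin{equation}\label{far}
\int_{\R^n\setminus B_\tau(x)}|u-\ell_+^s|(y)\,K(x-y)\dd y\le c\,\snail(u-H_\xi;B_1)+(1-s)c_\tau\big[\fl(0,1,\xi)+\eta\big]\,.
\end{equation}
\end{lemma}

\begin{proof}
Estimate \eqref{pointw} follows from \eqref{el1}. For $\ell$ as in the statement, \eqref{el1} also gives $|\ell_+^s-H_\xi|\le\eta(1+|y|)|\xi\cdot y|^{s-1}$. Since $s\ge3/4$, we deduce
\begin{equation}\label{two}
\int_{B_1}|u-H_\xi|\dd y\le c\,\fl(0,1,\xi)\,,\qquad\int_{\R^n}\frac{|\ell_+^s-H_\xi|}{(1+|y|)^{n+2s}}\dd y\le c\,\eta\,.
\end{equation}
In each of the three remaining estimates we write
$$
|u-\ell_+^s|\le|u-H_\xi|\mathbf{1}_{\R^n\setminus B_1}+|u-H_\xi|\mathbf{1}_{B_1}+|H_\xi-\ell_+^s|\,,
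$$
with $\ell(z)=\xi'\cdot z$ for \eqref{snaildecay} and $\ell(z)=\xi'\cdot(z-y)$ for \eqref{change}. Outside a ball of radius at least $\tau$ centered in $B_1$, the distance from the center is at least $(1+|z|)/c_\tau$. So the last two terms are controlled by \eqref{two}, and they retain the factor $1-s$ of the kernel. The first term produces $\snail(u-H_\xi;B_1)$. Its coefficient is exactly $\tau^s$ in \eqref{snaildecay} and at most $c_\tau$ in \eqref{change}. It is universal in \eqref{far}, where $|x-y|\ge|y|/2$ for $y\notin B_1$. The bound for $\fl(y,r,\xi')$ in \eqref{change} is immediate from the definition.
\end{proof}

\section{Proof of Theorem \ref{t3}}

The core of the proof is the following decay estimate, which we establish in Steps 1--4.

\begin{proposition}\label{decay}
For every $\alpha\in(0,1)$ there exist $s_0<1$, $\tau,\eps_1\in(0,1/2)$ and $c_2\ge1$, depending only on $n,\Lambda,\alpha$, with the following property. Let $s\ge s_0$, and let $u$ be a minimizer in $B_1$ with $0\in F(u)$ and $\exs(0,1,\xi)\le\eps\le\eps_1$, where $\xi\in\Sl$. Then there is $\xi'\in\Sl$ such that
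$$
|\xi'-\xi|\le c_2\eps\,,\qquad\exs(0,\tau,\xi')\le\tau^\alpha\eps\,.
$$
\end{proposition}

\subsection{Step 1: Curved half-space solutions}

In the next lemma, $a$ will be comparable to the distance from the free boundary. The estimate is uniform as $a\to0$, even in the range where $a^{1-s}$ is far from $1$.

\begin{lemma}\label{barrier}
Let $0<\delta\le1\le a_0$, and let $q(h)=\frac12Qh\cdot h$ with $Q$ symmetric. If $0<a\le a_0$, $1/a_0\le|b|\le a_0$ and $0<\eps\le1$, then
$$
\left|\int_{B_\delta}\big[(a+b\cdot h+\eps q(h))_+^s-(a+b\cdot h)_+^s\big]K(h)\dd h-\eps\tr(M(\kappa)Q)\right|\le\eps\,\omega(s)\,.
$$
Here $\omega$ depends only on $n,\Lambda,\delta,a_0,|Q|$, and $\omega(s)\to0$ as $s\to1$.
\end{lemma}

\begin{proof}
Constants may depend on the listed parameters. Write $h=r\theta$ and $t:=|b\cdot\theta|$; we may discard the directions with $t=0$. We apply \eqref{el2} with $A=a+rb\cdot\theta$ and $B=\eps r^2q(\theta)$. The remainder contributes at most
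$$
c(1-s)\eps^{3/2}\int_{\Sn}\int_0^\delta|a+rb\cdot\theta|^{s-3/2}r^{2-2s}\dd r\dd\theta\le c(1-s)\eps\int_{\Sn}t^{s-3/2}\dd\theta\le c(1-s)\eps\,,
$$
because $s-3/2\ge-3/4$. Since $\kappa q$ is even, the linear term equals
\begin{equation}\label{lin}
\frac{\eps s}{2}\int_{\Sn}\kappa(\theta)q(\theta)G(\theta)\dd\theta\,,\qquad G(\theta):=(1-s)t^{s-1}\int_0^\delta\big[(R+r)^{s-1}+(R-r)_+^{s-1}\big]r^{1-2s}\dd r\,,
\end{equation}
where $R:=a/t$. We replace the square bracket by $2R^{s-1}$ for $r<R$, and by $r^{s-1}$ for $r>R$. After the substitution $r=R\varrho$, the resulting error in the inner integral is at most
$$
R^{1-s}\int_0^\infty\big|(1+\varrho)^{s-1}+(1-\varrho)_+^{s-1}-2\,\mathbf{1}_{\{\varrho<1\}}-\varrho^{s-1}\mathbf{1}_{\{\varrho>1\}}\big|\varrho^{1-2s}\dd\varrho\le cR^{1-s}\,.
$$
Indeed, uniformly in $s$, the integrand is $O(\varrho^{3-2s})$ near $0$, $O(|1-\varrho|^{-1/4})$ near $1$, and $O(\varrho^{-1-s})$ at infinity.

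The modified integral can be computed. If $R\le\delta$, it equals
$$
\frac{R^{1-s}}{1-s}+\frac{\delta^{1-s}-R^{1-s}}{1-s}=\frac{\delta^{1-s}}{1-s}\,,
$$
so the dependence on $R$ cancels. If $R>\delta$, it equals $R^{s-1}\delta^{2-2s}/(1-s)$. In both cases
$$
\big|G(\theta)-\delta^{2-2s}\max\{a,t\delta\}^{s-1}\big|\le c(1-s)a^{1-s}t^{2s-2}\le c(1-s)t^{-1/2}\,.
$$
As $t\delta\le\max\{a,t\delta\}\le a_0$, dominated convergence gives $\int_{\Sn}|G-1|\dd\theta\to0$ as $s\to1$, uniformly in $a$ and $b$. It remains to note that $\frac12\int_{\Sn}\kappa q\dd\theta=\tr(M(\kappa)Q)$ in \eqref{lin}.
\end{proof}

\subsection{Step 2: Half-relaxed limits}

The constants $\tau$ and $c_2$ of Proposition \ref{decay} will be fixed in Step 4, in terms of $n,\Lambda,\alpha$ only. Suppose that the proposition fails for all choices of $s_0$ and $\eps_1$. Then there are kernels $K_k$ with $s_k\to1$, and minimizers $u_k$ in $B_1$ with $0\in F(u_k)$, such that
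$$
\exs_k(0,1,\xi_k)\le\eps_k\to0\,,\qquad N_k(\xi_k)=1\,,
$$
but the conclusion does not hold. Here $\eps_k>0$, since the case $\eps=0$ is trivial. We may assume that $M(\kappa_k)\to M$ and $\xi_k\to\xi$; by \eqref{symb}, $M\xi\cdot\xi=1$. Put
$$
U_k:=u_k^{1/s_k}\,,\qquad D_k:=B_1\cap\overline{\{u_k>0\}\cap B_1}\,,\qquad\phi_k(x):=\frac{U_k(x)-\xi_k\cdot x}{\eps_k}\quad\text{for }x\in D_k\,.
$$
Then $|\phi_k|\le1$. In $B_1$, we have $u_k>0$ where $\xi_k\cdot x>\eps_k$, and $u_k=0$ where $\xi_k\cdot x\le-\eps_k$.

The functions $v_k:=(u_k-H_{\xi_k})/\eps_k$ satisfy $L_kv_k=0$ in $B_1\cap\{\xi_k\cdot x>\eps_k\}$ and $\snail_k(v_k;B_1)\le1$. By \eqref{pointw}, $|v_k|\le|\xi_k\cdot x|^{s_k-1}$ in $B_1$. Lemma \ref{known}(ii) shows that a subsequence converges locally uniformly in $B_1\cap\{\xi\cdot x>0\}$. By the mean value theorem, $v_k-\phi_k\to0$ locally uniformly in the same set.

We keep this subsequence. For $x\in B_1$ in the closed half-space $\Pi:=\{\xi\cdot x\ge0\}$, we define
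$$
\phi^*(x):=\limsup_{k\to\infty,\ D_k\ni y\to x}\phi_k(y)\,,\qquad\phi_*(x):=\liminf_{k\to\infty,\ D_k\ni y\to x}\phi_k(y)\,.
$$
These functions are upper and lower semicontinuous, respectively, and
\begin{equation}\label{agree}
-1\le\phi_*\le\phi^*\le1\,,\qquad\phi_*=\phi^*\ \text{ in }B_1\cap\{\xi\cdot x>0\}\,,\qquad\phi_*(0)\le0\le\phi^*(0)\,.
\end{equation}

We shall use the following observation twice. Let $B_{2\varrho}(x_0)\Subset B_1$, and let $\rho_k=\xi_k\cdot x+O(\eps_k)$ in $C^1(B_1)$. Then, for large $k$,
\begin{equation}\label{slide}
U_k\ge\rho_k\ \text{ in }D_k\cap B_{2\varrho}(x_0)\quad\Longrightarrow\quad U_k\ge(\rho_k)_+\ \text{ in }B_\varrho(x_0)\,.
\end{equation}
Indeed, suppose that $\rho_k(y)>0$ at some $y\in B_\varrho(x_0)\setminus D_k$. Then $\xi_k\cdot y\ge-O(\eps_k)$. Moving from $y$ in the direction $\xi_k$, we meet a first point $z\in D_k$ within distance $O(\eps_k)$. There $U_k(z)=0$, so $\rho_k(z)\le0$. This is impossible, since $\rho_k$ increases along the segment.

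\subsection{Step 3: The local Neumann problem}

\begin{lemma}\label{neu}
There is a universal $c_0$ with the following property. Let $P$ be a quadratic polynomial and $x_0\in B_{1/2}\cap\Pi$.
\begin{itemize}
\item If $\phi^*-P$ has a local maximum at $x_0$ relative to $\Pi$, then either $\tr(MD^2P)\ge-c_0$, or $\xi\cdot x_0=0$ and $M\xi\cdot DP(x_0)\ge0$.
\item If $\phi_*-P$ has a local minimum at $x_0$ relative to $\Pi$, then either $\tr(MD^2P)\le c_0$, or $\xi\cdot x_0=0$ and $M\xi\cdot DP(x_0)\le0$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the first case. Adding $\eta|x-x_0|^2$ to $P$ and letting $\eta\to0$ at the end, we may assume that the maximum is strict in $\Pi\cap\bar B_{4\delta}(x_0)$, where $B_{4\delta}(x_0)\Subset B_{1/2}$. Let $x_k$ be a maximum point of $\phi_k-P$ on $D_k\cap\bar B_{4\delta}(x_0)$, and let $\gamma_k$ be the maximum value. The numbers $\gamma_k$ are bounded, and $x_k\to x_0$ along a subsequence. With $\rho_k:=\xi_k\cdot x+\eps_k(P+\gamma_k)$ we have
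\begin{equation}\label{touch}
u_k\le(\rho_k)_+^{s_k}\quad\text{in }B_{2\delta}(x_0)\,,\qquad U_k(x_k)=\rho_k(x_k)\,.
\end{equation}

Suppose that $u_k(x_k)=0$ for infinitely many $k$. Then $x_k\in F(u_k)$ and $|\xi_k\cdot x_k|\le\eps_k$, so that $\xi\cdot x_0=0$. Lemma \ref{visc} gives
$$
N_k(\xi_k+\eps_kDP(x_k))\ge1=N_k(\xi_k)\,.
$$
Dividing the difference by $\eps_k$ and using \eqref{symb}, we find $M\xi\cdot DP(x_0)\ge0$.

Otherwise $a_k:=\rho_k(x_k)>0$ for large $k$. Let $w_k$ equal $(\rho_k)_+^{s_k}$ in $B_\delta(x_k)$ and $u_k$ elsewhere. It is smooth near $x_k$ and touches $u_k$ from above at $x_k$ in all of $\R^n$. We claim that $L_kw_k(x_k)\le0$. If not, then $L_k(w_k-u_k)$ is bounded below by a positive constant near $x_k$, because $L_kw_k$ is continuous there and $L_ku_k=0$. Comparison with a small bump function then gives $(w_k-u_k)(x_k)>0$, a contradiction.

Let $\ell_k$ be the first order Taylor polynomial of $\rho_k$ at $x_k$. By \eqref{LH}, $L_k[(\ell_k)_+^{s_k}](x_k)=0$. Since $(\ell_k)_+^{s_k}$ and $w_k$ agree at $x_k$, subtraction gives
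\begin{align*}
0&\le\int_{B_\delta(x_k)}\big[(\rho_k)_+^{s_k}-(\ell_k)_+^{s_k}\big](y)K_k(x_k-y)\dd y+\int_{\R^n\setminus B_\delta(x_k)}\big[u_k-(\ell_k)_+^{s_k}\big](y)K_k(x_k-y)\dd y\\
&=:{\rm(I)}+{\rm(II)}\,.
\end{align*}
Lemma \ref{barrier}, with $a=a_k$, $b=D\rho_k(x_k)$ and $Q=D^2P$, gives
$$
{\rm(I)}=\eps_k\tr(MD^2P)+o(\eps_k)\,.
$$
Estimate \eqref{far} applies with $\tau=\delta$ and $\eta=O(\eps_k)$. It gives $|{\rm(II)}|\le c_0\eps_k+o(\eps_k)$, where $c_0$ is universal and in particular independent of $P$ and $\delta$. Hence $\tr(MD^2P)\ge-c_0$.

In the second case we first obtain $U_k\ge\rho_k$ on $D_k\cap\bar B_{4\delta}(x_0)$. By \eqref{slide}, the reverse of the inequality in \eqref{touch} holds. The rest of the argument is unchanged, with the inequalities reversed.
\end{proof}

Let $\mathcal Rx:=x-2(\xi\cdot x)M\xi$. This reflection fixes $\partial\Pi$, maps $M\xi$ to $-M\xi$, and satisfies $\mathcal RM\mathcal R^{T}=M$. We extend $\phi^*$ and $\phi_*$ evenly with respect to $\mathcal R$. The extensions are defined in a ball $B_{\varrho_0}$ of universal radius. We claim that there
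\begin{equation}\label{subsup}
\tr(MD^2\phi^*)\ge-c_0\,,\qquad\tr(MD^2\phi_*)\le c_0\qquad\text{in the viscosity sense}\,.
\end{equation}
Away from $\partial\Pi$ this is Lemma \ref{neu}. On $\partial\Pi$ we argue as in \cite{DS}. Suppose that $\phi^*-P$ has a strict local maximum at $x_0\in\partial\Pi$. Replacing $P$ by $(P+P\circ\mathcal R)/2$ preserves this property and the value of $\tr(MD^2P)$, and it makes $M\xi\cdot DP$ vanish on $\partial\Pi$. For small $\eta>0$, put $P_\eta:=P-\eta\,\xi\cdot x$. Then $\phi^*-P_\eta$ has a local maximum relative to $\Pi$ near $x_0$, and $M\xi\cdot DP_\eta=-\eta<0$ on $\partial\Pi$. So the first alternative of Lemma \ref{neu} must hold. The argument for $\phi_*$ uses $P+\eta\,\xi\cdot x$ instead.

By \eqref{subsup}, $\phi^*+c|x|^2$ is subharmonic and $\phi_*-c|x|^2$ is superharmonic for the operator $\tr(MD^2\,\cdot)$. We apply the mean value inequalities on the ellipsoids $E_r:=x+M^{1/2}B_r$. By \eqref{agree}, the two functions agree almost everywhere, and so
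$$
\phi^*(x)\le\mint_{E_r}\phi^*\dd y+cr^2=\mint_{E_r}\phi_*\dd y+cr^2\le\phi_*(x)+cr^2\,.
$$
Letting $r\to0$, we conclude that $\phi^*=\phi_*=:\phi$ everywhere in $B_{\varrho_0}$. This function is continuous and even with respect to $\mathcal R$. It satisfies $\phi(0)=0$, $|\phi|\le1$ and $|\tr(MD^2\phi)|\le c_0$.

\subsection{Step 4: Excess decay}

Let $\alpha_1:=(1+\alpha)/2$. By the interior $C^{1,\alpha_1}$-estimate for the Poisson equation, there is $c_1\equiv c_1(n,\Lambda,\alpha)\ge1$ such that $p:=D\phi(0)$ satisfies
$$
|p|\le c_1\,,\qquad\sup_{\bar B_{2\tau}}|\phi(x)-p\cdot x|\le c_1\tau^{1+\alpha_1}\quad\text{for all }\tau\le\varrho_0/4\,.
$$
By evenness, $M\xi\cdot p=0$. We now fix $c_2:=2c_1$, and $\tau\equiv\tau(n,\Lambda,\alpha)\le\varrho_0/4$ such that $(2c_1+2)\tau^{\alpha_1}\le\tau^\alpha$.

By \eqref{symb}, $N_k(\xi_k+\eps_kp)=1+o(\eps_k)$. Therefore
$$
\xi_k':=\frac{\xi_k+\eps_kp}{N_k(\xi_k+\eps_kp)}=\xi_k+\eps_kp+o(\eps_k)\,,\qquad N_k(\xi'_k)=1\,,
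$$
and $|\xi_k'-\xi_k|\le c_2\eps_k$ for large $k$. Since $\phi^*=\phi_*=\phi$, for large $k$ we also have
$$
|U_k(x)-\xi_k'\cdot x|\le2c_1\tau^{1+\alpha_1}\eps_k\qquad\text{for }x\in D_k\cap\bar B_{2\tau}\,.
$$
Together with \eqref{slide}, this gives $\fl_k(0,\tau,\xi_k')\le2c_1\tau^{\alpha_1}\eps_k$. As $s_k\to1$, estimate \eqref{snaildecay} gives
$$
\tau^{-s_k}\snail_k(u_k-H_{\xi_k'};B_\tau)\le\tau^{s_k}\eps_k+o(\eps_k)\le2\tau^{\alpha_1}\eps_k
$$
for large $k$. Adding the two estimates, we obtain $\exs_k(0,\tau,\xi_k')\le\tau^\alpha\eps_k$. This contradicts the choice of $u_k$, and Proposition \ref{decay} is proved.

\subsection{Step 5: Iteration and conclusion}

Let $u$ be as in Theorem \ref{t3}; constants now also depend on $\alpha$. If $y\in F(u)\cap B_{1/2}$, then $|\xi\cdot y|\le\eps$, and \eqref{change} gives $\exs(y,1/2,\xi)\le c\eps$. We choose $\eps_0$ so small that $c\eps_0\le\eps_1$, and apply Proposition \ref{decay} repeatedly to the rescalings of $u$ at $y$. This produces $\xi^0=\xi,\xi^1,\xi^2,\ldots\in\Sl$ with
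$$
\exs(y,\tau^j/2,\xi^j)\le c\eps\tau^{j\alpha}\,,\qquad|\xi^{j+1}-\xi^j|\le c\eps\tau^{j\alpha}\,.
$$
The vectors $\xi^j$ converge to some $\xi(y)\in\Sl$, with $|\xi(y)-\xi^j|\le c\eps\tau^{j\alpha}$. The rescaled form of \eqref{change} now gives \eqref{camp}.

Let $y,z\in F(u)\cap B_{1/2}$ with $|y-z|\le1/4$. We use \eqref{camp} at both points with $r=2|y-z|$, and compare the two approximations of $u^{1/s}$ in $B_{|y-z|}(y)$. This yields
$$
|\xi(y)\cdot(z-y)|\le c\eps|y-z|^{1+\alpha}\,,\qquad|\xi(y)-\xi(z)|\le c\eps|y-z|^\alpha\,.
$$
In $B_1$, $u$ vanishes where $\xi\cdot x\le-\eps$ and is positive where $\xi\cdot x>\eps$. So, for small $\eps_0$, every line parallel to $\xi$ that meets $B_{1/3}$ crosses $F(u)\cap B_{1/2}$. By the first inequality, and since $|\xi(y)-\xi|\le c\eps$, it does so only once. The two inequalities show that the resulting graph has $C^{1,\alpha}$-norm at most $c\eps$. The proof of Theorem \ref{t3} is complete.

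\section{Proof of Theorems \ref{t4} and \ref{t5}}

We fix $\alpha$, and let $\eps_0$ and $s_0$ be as in Theorem \ref{t3}. The thresholds $s_1,s_2$ are always taken larger than $s_0$.

\subsection{Step 1: Regular points of the local limit}

\begin{lemma}\label{transfer}
Let $u_k\to u$ be as in Lemma \ref{compact}, case {\rm(B)}.
\begin{itemize}
\item[(i)] Every limit of points $x_k\in F(u_k)$ belongs to $F(u)$.
\item[(ii)] If $y\in F(u)\setminus{\rm Sing}(u)$, then there are $r\in(0,1]$ and vectors $\xi_k$ with $N_k(\xi_k)=1$ such that $\exs_k(y,r,\xi_k)\le\eps_0$ for all large $k$.
\end{itemize}
\end{lemma}

\begin{proof}
At a limit point as in (i), $u$ vanishes by uniform convergence. By the last assertion of Lemma \ref{compact}, $u$ does not vanish in a neighbourhood of that point. This proves (i).

For (ii), the function $u$ is a minimizer of the local functional in Lemma \ref{ACW}. We take $\xi$ and $r\le1$ as in \eqref{locflat}, with $\eta:=\eps_0/4$. By \eqref{symb}, $\xi_k:=\xi/N_k(\xi)\to\xi$. The function $u$ vanishes near the compact set $\bar B_r(y)\cap\{\xi\cdot(x-y)\le-2\eta r\}$, so $u_k$ vanishes on this set for large $k$. Moreover, $u_k^{1/s_k}\to u$ uniformly on $\bar B_r(y)$. These two facts and \eqref{locflat} give $\fl_k(y,r,\xi_k)\le3\eta$ for large $k$. Finally, $\snail_k(u_k;B_r(y))\to0$ by Lemma \ref{compact}, and $\snail_k(H_{\xi_k};B_r)\le c(1-s_k)\to0$.
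\end{proof}

\subsection{Step 2: Proof of Theorem \ref{t4}}

We claim that there is $R\equiv R(n,\Lambda,\alpha)\ge4$ with the following property. If $s\ge1-1/R$, and $u$ is a minimizer in $B_R$ with $0\in F(u)$, then
$$
\exs(0,r,\xi)\le\eps_0\qquad\text{for some $r\in[1/R,1]$ and some $\xi\in\Sl$}\,.
$$
Otherwise we find counterexamples $u_k$ with $R=k$. By Lemma \ref{compact}, a subsequence converges to a minimizer $u$ of a local functional, and $0\in F(u)$ by Lemma \ref{transfer}(i). Since $n<n_*$, the set ${\rm Sing}(u)$ is empty. Lemma \ref{transfer}(ii) then gives a contradiction for large $k$.

If $u$ is a minimizer in $B_1$ with $0\in F(u)$, we apply the claim to $R^su(\cdot/R)$. We obtain a radius $r\in[R^{-2},R^{-1}]$ at which the excess of $u$ is at most $\eps_0$. Theorem \ref{t3}, rescaled to $B_r$, gives the graph property and \eqref{camp2}.

Finally, let $u$ be a minimizer in $\R^n$; after a translation, $0\in F(u)$. By \eqref{camp2} and scaling, for every $T>0$ there is $\xi_T\in\Sl$ such that
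$$
\fl(0,r,\xi_T)\le c\,(r/T)^\alpha\qquad\text{for all }r\le T/c\,.
$$
Along a sequence $T\to\infty$ we have $\xi_T\to\xi\in\Sl$. It follows that $u=H_\xi$ in every ball $B_r$. This proves Theorem \ref{t4}, and with it Theorems \ref{t1} and \ref{t2}.

\subsection{Step 3: Proof of Theorem \ref{t5}}

We claim that there is $R\equiv R(n,\Lambda,\alpha,d)\ge4$ with the following property. Let $s\ge1-1/R$, and let $u$ be a minimizer in $B_R$ with $0\in F(u)$. Then there are finitely many balls $B_{r_i}(x_i)$, with $x_i\in F(u)\cap\bar B_1$ and $r_i\le1/2$, such that the set $G:=(F(u)\cap\bar B_1)\setminus\bigcup_iB_{r_i}(x_i)$ satisfies
\begin{equation}\label{cover}
\sum_ir_i^d\le\frac12\,,\qquad G\cap\Sigma(u)=\emptyset\,,\qquad\Hd^{n-1}(G)\le R\,.
\end{equation}
Suppose that $u_k$ are counterexamples with $R=k$, and let $u$ be the limit of a subsequence given by Lemma \ref{compact}. By Lemma \ref{ACW}, the compact set ${\rm Sing}(u)\cap\bar B_1$ has zero $\Hd^d$-measure. We cover it by finitely many open balls, with radii $\varrho_i\le1/4$ and $\sum_i(2\varrho_i)^d\le1/2$. The remaining part of $F(u)\cap\bar B_1$ is compact and contains no singular points. We cover it by finitely many balls $B_{r/4}(y)$, with $y$ and $r$ as in Lemma \ref{transfer}(ii).

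By Lemma \ref{transfer}(i), the two families together cover $F(u_k)\cap\bar B_1$ for large $k$. By Theorem \ref{t3}, the balls of the second family contain no points of $\Sigma(u_k)$, and the area of $F(u_k)$ in their union is bounded independently of $k$. We discard the balls of the first family that do not meet $F(u_k)\cap\bar B_1$. We replace each of the others by a ball of twice the radius, centered at a point of $F(u_k)\cap\bar B_1$ lying in it. Then \eqref{cover} holds for $u_k$ when $k$ is large, a contradiction.

Now let $u$ be as in the claim. Since $B_{Rr_i}(x_i)\subset B_R$, we can apply the claim to the rescaling of $u$ in each $B_{r_i}(x_i)$, and continue inductively. The radii of the balls of the $j$-th generation satisfy
$$
\sum r^{n-1}\le\sum r^d\le2^{-j}\,.
$$
Let $Z$ be the set of points that lie in a ball of every generation. Then $\Hd^d(Z)=0$, hence $\Hd^{n-1}(Z)=0$, and $\Sigma(u)\cap\bar B_1\subset Z$. The set $(F(u)\cap\bar B_1)\setminus Z$ is covered by the rescaled sets $G$ of all generations. Therefore
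$$
\Hd^d(\Sigma(u)\cap\bar B_1)=0\,,\qquad\Hd^{n-1}(F(u)\cap\bar B_1)\le R\sum_{j\ge0}2^{-j}=2R\,.
$$
In general, if $B_{2r}(x_0)\subset\Omega$, we cover $F(u)\cap B_r(x_0)$ by at most $c(n,R)$ balls of radius $r/R$ centered in this set. Applying the last display in each of them, after rescaling, completes the proof of Theorem \ref{t5}.

\end{document}
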